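\documentclass[reqno,english]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{mydef}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{obs}[theorem]{Observation}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\sub}{\subseteq}
\newcommand{\mn}{\medskip\noindent}

\title[The Erd\H{o}s--Szemer\'edi sunflower conjecture]{The Erd\H{o}s--Szemer\'edi sunflower conjecture and \\ a forbidden intersection theorem for sunflowers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Erd\H{o}s and Szemer\'edi (1978) conjectured that, for each $r$, a family of subsets of an $n$-element set with no sunflower of $r$ sets is exponentially smaller than $2^n$. The case $r=3$ was settled by the polynomial method in 2016. We prove the conjecture for every $r$. We also show that the size of the petals can be prescribed, in analogy with the forbidden intersection theorem of Frankl and R\"odl.
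\end{abstract}
\maketitle

\section{Introduction}\label{Intro}

Sunflowers are among the basic unavoidable structures in set systems, and bounds for them are used throughout combinatorics, number theory and complexity theory. An \emph{$r$-sunflower} consists of $r$ distinct sets $S_1,\ldots,S_r$ whose pairwise intersections all equal one set $K$, the \emph{kernel}. The sets $S_a\setminus K$ are its \emph{petals}. Erd\H{o}s and Rado \cite{ER} showed that every large enough family of $k$-element sets contains an $r$-sunflower. Their bound was greatly improved by Alweiss, Lovett, Wu and Zhang \cite{ALWZ}, whose theorem we state with the refinements of \cite{Rao,BCW}.

\begin{theorem}[\cite{ALWZ,Rao,BCW}]\label{thm:ALWZ}
For an absolute constant $C$ and all $r,k\ge 2$, a family of $k$-element sets with no $r$-sunflower has at most $(Cr\log k)^k$ members.
\end{theorem}

The proof of Theorem \ref{thm:ALWZ} grew into the method of fragments, which led to the fractional Kahn--Kalai theorem \cite{FKNP} and then to Park and Pham's proofs of Talagrand's conjecture on selector processes \cite{PPsel} and of the Kahn--Kalai conjecture \cite{PPKK}. The logarithm in Theorem \ref{thm:ALWZ} is the same as the one in the Kahn--Kalai bound. For thresholds it is necessary. For sunflowers, two classical conjectures predict that it is not. The first, of Erd\H{o}s and Rado, asks for a bound $C_r^k$. The second, of Erd\H{o}s and Szemer\'edi \cite{ES}, concerns dense families: it asks for a bound $(2-\varepsilon_r)^n$, for large $n$, on families of subsets of an $n$-element set.

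In this paper we prove the second conjecture (Theorem \ref{thm:ES}), together with a version in which the petals have a prescribed size (Theorem \ref{thm:FR}). The statements come first, followed by their history and the ideas behind them.

Throughout, $X$ is a set of size $n\ge 1$, and $\mu(\cF)=2^{-n}|\cF|$ is the uniform measure of a family $\cF\sub 2^X$.

\begin{theorem}\label{thm:ES}
Let $r\ge 3$. If $\cF\sub 2^X$ contains no $r$-sunflower, then
\[
\mu(\cF)\le 4\exp\left(-\frac{n}{32r^3}\right).
\]
\end{theorem}

Frankl and R\"odl \cite{FR} showed that forbidding a single even Hamming distance, bounded away from $0$ and $n$ by a constant multiple of $n$, makes a family exponentially small. Two sets of equal size at distance $2d$ form a $2$-sunflower with petals of size $d$. Our second theorem treats any number of petals.

\begin{theorem}\label{thm:FR}
For each $r\ge2$ there are $c,C>0$ with the following property. Let $d\ge 1$ be an integer, and suppose that $\cF\sub 2^X$ contains no $r$-sunflower all of whose petals have size exactly $d$. Then
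\[
\mu(\cF)\le \left(\frac{Cd}{n}\right)^{cd}.
\]
\end{theorem}

This is best possible apart from the values of $c$ and $C$. Indeed, for $2d\le n$, a maximal family with all Hamming distances greater than $2d$ contains no such sunflower and has measure at least $(2d/(en))^{2d}$.

We do not settle the Erd\H{o}s--Rado conjecture. Our argument does, however, give a bound with no logarithm and no dependence on the ground set. Write $\partial_h\cF$ for the collection of $h$-element sets contained in members of $\cF$.

\begin{theorem}\label{thm:shadow}
Let $r\ge3$, $k\ge1$ and $h=k-\lceil k/(r-1)\rceil$. If $\cF$ is a finite family of $k$-element sets with no $r$-sunflower, then
\[
|\cF|\le r^2\,4^k\,|\partial_h\cF|.
\]
\end{theorem}

The Erd\H{o}s--Rado conjecture is the same kind of assertion with $h=0$ and with $4$ replaced by a constant depending on $r$. For three petals Theorem \ref{thm:shadow} reaches $h=\lfloor k/2\rfloor$. On a ground set of size $n\ge k$ we have $\binom nh\le e^k(n/k)^h$, so it gives $|\cF|\le 9\,(11\sqrt{n/k})^k$. This improves on Theorem \ref{thm:ALWZ} whenever $n=o(k\log^2k)$.

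\mn\textbf{More context and definitions.} For fixed $r$, the Erd\H{o}s--Rado theorem yields $\mu(\cF)\le \exp(-\Omega(\sqrt n))$ for families with no $r$-sunflower, and the Erd\H{o}s--Rado conjecture would yield $\exp(-\Omega(n))$; see \cite{ES,DEGKM,ASU}. Theorem \ref{thm:ALWZ} gives $\exp(-\Omega(n/\log n))$ \cite{ALWZ}. Frankl and R\"odl \cite{FR} obtained an exponential bound for \emph{weak} sunflowers, in which only the sizes of the pairwise intersections must agree.

For $r=3$, Alon, Shpilka and Umans \cite{ASU} reduced the Erd\H{o}s--Szemer\'edi conjecture to the cap set problem, which was solved by Ellenberg and Gijswijt \cite{EG} following Croot, Lev and Pach \cite{CLP}. Naslund and Sawin \cite{NS} then gave a direct proof, with the bound $|\cF|\le(3/2^{2/3}+o(1))^n$. To our knowledge the conjecture has remained open for every $r\ge4$, and Theorem \ref{thm:FR} is new already for $r=3$.

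The covering questions surrounding \cite{PPsel} have recently been answered. Li \cite{Li} proved the fractional form of Talagrand's discrete convexity conjecture, and the preprints \cite{OAI1,OAI2} prove the full conjecture and the equivalence of the two expectation thresholds. These results leave the logarithm in Theorem \ref{thm:ALWZ} untouched. The method of fragments finds each petal inside its own random subset of the ground set, and a random set contains a transversal of $k$ disjoint blocks of size $D$ only when its density is of order at least $(\log k)/D$. To avoid this loss we find all the petals at once, by linear algebra.

It is convenient to work with words. Let $\Sigma$ be a finite alphabet and $[k]=\{1,\ldots,k\}$, and from now on put
\[
s=r-1.
\]
A tuple of letters is \emph{constant} if its entries are all equal, and \emph{rainbow} if they are all different. For $J\sub[k]$, the words $x^0,\ldots,x^s\in\Sigma^k$ form a \emph{$J$-sunflower} if $(x_i^0,\ldots,x_i^s)$ is rainbow for $i\in J$ and constant for $i\notin J$. We call $|J|$ its \emph{width}. A sunflower of positive width consists of $r$ distinct words, and a set of words containing no such sunflower is \emph{sunflower-free}. The \emph{density} of $A\sub\Sigma^k$ is $|A|/|\Sigma|^k$.

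\mn\textbf{Reformulations.} Theorem \ref{thm:ES} will follow from its analog for words, which is the $r$-petal form of the weak sunflower conjecture of \cite{ASU}.

\begin{theorem}\label{thm:words}
Let $r\ge3$. Every sunflower-free $A\sub[D]^k$ has density at most $(es^2/D)^{k/s}$. In particular, $|A|\le (4D^{1-1/(r-1)})^k$.
\end{theorem}

For $r=3$ and large $D$, this lowers the exponent of $D$ from the value $2/3$ in \cite{NS} to $1/2$.

All our results come from the next theorem. For $A\sub\Sigma^k$ and $B\sub[k]$, let $x_{-B}$ be the word $x$ with the positions in $B$ erased, and let $A_{-B}=\{x_{-B}:x\in A\}$. We count $1$ as a prime power.

\begin{theorem}\label{thm:key}
Let $r\ge2$, $1\le q\le k$ and $m=\lceil q/s\rceil$. Suppose that $A\sub\Sigma^k$ satisfies
\begin{equation}\label{large}
|A|>s^{m+1}\sum_{B\in\binom{[k]}m}|A_{-B}|.
\end{equation}
\begin{enumerate}[\upshape(a)]
\item The set $A$ contains a sunflower of positive width.
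\item If $q$ is a prime power and $k=2q-1$, then $A$ contains a sunflower of width exactly $q$.
\end{enumerate}
\end{theorem}

The proof belongs to the slice rank method \cite{CLP,EG,Tao,BCC}, although we will not need its terminology. One looks for a function of $r$ letters that is nonzero on constant tuples, vanishes on tuples that are neither constant nor rainbow, and is a sum of terms each of which depends very simply on one of the letters. For $r=3$, Naslund and Sawin use
\[
1-\one[t_0=t_1]-\one[t_1=t_2]-\one[t_0=t_2].
\]
For $r=4$, the corresponding inclusion--exclusion formula contains $\one[t_0=t_1]\one[t_2=t_3]$, which is not simple in any letter.

The new point is that the values on rainbow tuples are unconstrained, like the free entries in Haemers' rank bound \cite{Haemers}. They need not be symmetric, or equal to one another. We choose them by interpolating in one letter after another (Lemma \ref{lem:letter}). Part (a) then takes only a count of dimensions, and part (b) adds a congruence of the kind used by Frankl and Wilson \cite{FW}. To pass from prime powers to all widths we use dependent random choice and the three primes theorem, as Keevash and Long \cite{KL} did for pairs of words.

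\mn\textbf{Organization.} Section \ref{sec:ES} reduces Theorem \ref{thm:ES} to Theorem \ref{thm:key} and proves the latter. Theorems \ref{thm:FR} and \ref{thm:shadow} are deduced in Sections \ref{sec:FR} and \ref{sec:shadow}. Apart from Hoeffding's inequality and Bertrand's postulate, the only outside result used in these proofs is the three primes theorem, in Section \ref{sec:FR}. Constants are chosen for convenience, and all logarithms are natural.

\section{Proof of Theorem \ref{thm:ES}}\label{sec:ES}

\subsection{Reductions between Theorem \ref{thm:ES}, Theorem \ref{thm:words} and Theorem \ref{thm:key}}\label{sec:red}

We pass from sets to words by a standard averaging argument; compare \cite{ES,ASU}.

\begin{obs}\label{obs:embed}
Let $\cF\sub2^X$, and let $D,k$ be positive integers with $Dk\le n/4$. There is $A\sub[D]^k$ of density at least $\mu(\cF)-2e^{-n/8}$ such that, for each $d\ge1$, if $A$ contains a sunflower of width $d$, then $\cF$ contains an $r$-sunflower with all petals of size $d$.
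\end{obs}

\begin{proof}[Justification]
By Hoeffding's inequality, the sets whose size lies outside $[n/4,3n/4]$ have measure at most $2e^{-n/8}$. So for some integer $\ell\in[n/4,3n/4]$, the proportion of $\ell$-element sets that belong to $\cF$ is at least $\mu(\cF)-2e^{-n/8}$.

Choose uniformly at random a set $K\sub X$ of size $\ell-k$ and distinct elements $v(i,t)\in X\setminus K$, for $i\in[k]$ and $t\in[D]$. This is possible because $k\le\ell$ and $Dk\le n-\ell$. For $x\in[D]^k$ put
\[
\varphi(x)=K\cup\{v(i,x_i):i\in[k]\}.
\]
Each $\varphi(x)$ is a uniformly random $\ell$-element set, so for some outcome $A=\varphi^{-1}(\cF)$ has the required density. If $x^0,\ldots,x^s$ is a $J$-sunflower with $J\neq\emptyset$, then its image is an $r$-sunflower with petals $\{v(i,x_i^a):i\in J\}$, $0\le a\le s$.
\end{proof}

For $A\sub[D]^k$ and $|B|=m$ we have $|A_{-B}|\le D^{k-m}$. Thus, if \eqref{large} fails, the density of $A$ is at most
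\begin{equation}\label{density}
s^{m+1}\binom km D^{-m}\le s\left(\frac{eks}{mD}\right)^m.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:words} from Theorem \ref{thm:key}]
We may assume $D>es^2$. Take $q=k$, so that $m\ge k/s$. By Theorem \ref{thm:key}(a) and \eqref{density}, every sunflower-free $A\sub[D]^k$ has density at most
\begin{equation}\label{prefactor}
s\,(es^2/D)^m\le s\,(es^2/D)^{k/s}.
\end{equation}
The Cartesian power $A^N\sub[D]^{kN}$ is again sunflower-free, since a sunflower of positive width has positive width in one of the $N$ blocks. Apply \eqref{prefactor} to $A^N$, take $N$th roots and let $N\to\infty$. This gives the first assertion. The second follows because $(es^2)^{1/s}\le4$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ES} from Theorem \ref{thm:words}]
Let $D=8s^2\ge e^2s^2$ and $k=\lfloor n/(32s^2)\rfloor$. If $k=0$, the claimed bound exceeds $1$. Otherwise the set $A$ of Observation \ref{obs:embed} is sunflower-free, so its density is at most $e^{-k/s}$. As $s\ge2$,
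\[
\mu(\cF)\le e^{-k/s}+2e^{-n/8}\le (e^{1/2}+2)\,e^{-n/(32s^3)}\le 4e^{-n/(32r^3)}.\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:key}}\label{sec:key}

Fix $r,q,k,m$ and $A$ as in the theorem. Let $\FF$ be an infinite field, and identify $\Sigma$ with a subset of $\FF$. For part (b), we take $\FF$ of prime characteristic $p$, where $q$ is a power of $p$.

The plan is to find a word $y\in A$ and to count the sunflowers through $y$ with suitable weights. The trivial sunflower $(y,\ldots,y)$ will have weight $1$, while the total weight will be $0$. Some other sunflower must then be present. We begin with a single position.

\begin{mydef}\label{def:low}
For $a\in[s]$, a function $\tau(t_1,\ldots,t_s)$ from $\Sigma^s$ to $\FF$ is \emph{$a$-low} if, whenever all variables other than $t_a$ are fixed, it agrees on $\Sigma$ with a polynomial in $t_a$ of degree less than $a$.
\end{mydef}

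\noindent The coefficients of this polynomial may depend on the other variables in any way.

\begin{lemma}\label{lem:letter}
Fix $t_0\in\Sigma$, and let $\delta:\Sigma^s\to\FF$ be the indicator of $(t_0,\ldots,t_0)$. There are functions $\rho,\tau_1,\ldots,\tau_s:\Sigma^s\to\FF$ such that
\begin{equation}\label{identity}
\delta+\rho=\tau_1+\cdots+\tau_s,
\end{equation}
each $\tau_a$ is $a$-low, and $\rho(t_1,\ldots,t_s)=0$ unless $(t_0,t_1,\ldots,t_s)$ is rainbow.
\end{lemma}

\begin{proof}
Starting from $R_0=\delta$, we define $\tau_a$ and $R_a$ for $a=1,\ldots,s$ in turn. Fix all variables other than $t_a$, and regard $R_{a-1}$ as a function of $t_a$. The set $Z=\{t_0,t_1,\ldots,t_{a-1}\}$ has at most $a$ elements. On this line, let $\tau_a$ be the unique polynomial in $t_a$ of degree less than $|Z|$ that agrees with $R_{a-1}$ on $Z$. This defines an $a$-low function on $\Sigma^s$. Put $R_a=R_{a-1}-\tau_a$.

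We claim that
\begin{equation}\label{remainder}
R_a(t_1,\ldots,t_s)=0\quad\text{unless $t_0,t_1,\ldots,t_a$ are distinct.}
\end{equation}
For $a=0$ there is nothing to prove. Let $a\ge1$, and assume the claim for $a-1$. If there is a repetition among $t_0,\ldots,t_{a-1}$, then $R_{a-1}$ vanishes for every value of $t_a$, and hence so do $\tau_a$ and $R_a$. If $t_a\in\{t_0,\ldots,t_{a-1}\}$, then $R_a=0$ by the choice of $\tau_a$. This proves \eqref{remainder}.

Since $\delta-R_s=\tau_1+\cdots+\tau_s$, we can take $\rho=-R_s$.
\end{proof}

\noindent For example, when $r=3$ the right-hand side of \eqref{identity} is
\[
\one[t_2=t_0]-\one[t_1\ne t_0]\,\frac{t_2-t_1}{t_0-t_1},
\]
where the second term is read as $0$ if $t_1=t_0$.

Next we find weights on $A$ that cancel any product which is low in enough positions.

\begin{mydef}\label{def:null}
For $a\in[s]$, a function $u:A\to\FF$ is \emph{$a$-null} if
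\begin{equation}\label{null}
\sum_{x\in A}u(x)\,g(x_{-B})\prod_{i\in B}P_i(x_i)=0
\end{equation}
for every $B\in\binom{[k]}m$, every function $g:A_{-B}\to\FF$, and all polynomials $P_i$ of degree less than $a$.
\end{mydef}

\begin{prop}\label{prop:null}
There are $y\in A$ and functions $u_1,\ldots,u_s$ such that, for each $a\in[s]$, the function $u_a$ is $a$-null and $u_a(y)=1$.
\end{prop}

\begin{proof}
It suffices to impose \eqref{null} when $g$ is the indicator of a single element of $A_{-B}$ and each $P_i$ is one of $1,t,\ldots,t^{a-1}$. So the space $U_a$ of $a$-null functions has codimension at most
\[
M:=s^m\sum_{B\in\binom{[k]}m}|A_{-B}|
\]
in $\FF^A$. Let $Y_a$ be the set of words at which every member of $U_a$ vanishes. Then $\dim U_a\le|A|-|Y_a|$, so $|Y_a|\le M$. By \eqref{large} we have $|A|>sM$, and thus some $y\in A$ lies outside $Y_1\cup\cdots\cup Y_s$. For each $a$, choose a member of $U_a$ that is nonzero at $y$, and rescale it.
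\end{proof}

Fix such $y$ and $u_1,\ldots,u_s$. For $i\in[k]$, let $\delta_i,\rho_i,\tau_{i,1},\ldots,\tau_{i,s}$ be the functions given by Lemma \ref{lem:letter} with $t_0=y_i$. For $\mathbf x=(x^1,\ldots,x^s)\in A^s$, write
\[
\mathbf x_i=(x^1_i,\ldots,x^s_i),\qquad u(\mathbf x)=u_1(x^1)\cdots u_s(x^s).
\]
For $J\sub[k]$, our weighted count of $J$-sunflowers is
\[
W(J)=\sum_{\mathbf x\in A^s}u(\mathbf x)\prod_{i\in J}\rho_i(\mathbf x_i)\prod_{i\notin J}\delta_i(\mathbf x_i).
\]
A term of this sum can be nonzero only if $y,x^1,\ldots,x^s$ is a $J$-sunflower. Therefore $W(\emptyset)=1$, and
\begin{equation}\label{witness}
\text{if $W(J)\ne0$, then $A$ contains a $J$-sunflower.}
\end{equation}

\begin{lemma}\label{lem:cancel}
For $I\sub[k]$ let $G(I)=\sum_{J\sub I}W(J)$. If $|I|\ge q$, then $G(I)=0$.
\end{lemma}

\begin{proof}
Summing over $J\sub I$ and then using \eqref{identity} gives
\begin{align*}
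G(I)&=\sum_{\mathbf x\in A^s}u(\mathbf x)\prod_{i\in I}(\delta_i+\rho_i)(\mathbf x_i)\prod_{i\notin I}\delta_i(\mathbf x_i)\\
&=\sum_{\pi:I\to[s]}\ \sum_{\mathbf x\in A^s}u(\mathbf x)\prod_{i\in I}\tau_{i,\pi(i)}(\mathbf x_i)\prod_{i\notin I}\delta_i(\mathbf x_i).
\end{align*}
We show that the inner sum vanishes for each $\pi$. Since $|I|\ge q$, there are $a\in[s]$ and a set $B\sub I$ of size $m=\lceil q/s\rceil$ on which $\pi$ equals $a$. Fix all the words $x^b$ with $b\ne a$. For $i\in B$, the factor $\tau_{i,a}(\mathbf x_i)$ is now a polynomial in $x_i^a$ of degree less than $a$. The product of the factors with $i\notin B$ is a function of $x^a_{-B}$. As $u_a$ is $a$-null, the sum over $x^a\in A$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:key}]
By Lemma \ref{lem:cancel}, $\sum_{J\sub[k]}W(J)=0$. Since $W(\emptyset)=1$, some nonempty $J$ has $W(J)\ne0$, and (a) follows from \eqref{witness}.

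For (b), M\"obius inversion gives $W(J)=\sum_{I\sub J}(-1)^{|J\setminus I|}G(I)$. A set $I$ with $|I|<q$ lies in $\binom{2q-1-|I|}{q-1}$ subsets of $[2q-1]$ of size $q$. So by Lemma \ref{lem:cancel},
\begin{equation}\label{level}
\sum_{|J|=q}W(J)=\sum_{|I|<q}(-1)^{q-|I|}\binom{2q-1-|I|}{q-1}G(I).
\end{equation}
In characteristic $p$, for $0\le j<q$,
\[
(1+z)^{2q-1-j}=(1+z^q)(1+z)^{q-1-j}.
\]
The coefficient of $z^{q-1}$ here is $1$ if $j=0$ and $0$ otherwise. Hence the right-hand side of \eqref{level} equals $(-1)^qG(\emptyset)=(-1)^q$. Some $J$ of size $q$ therefore has $W(J)\ne0$, and \eqref{witness} gives (b).
\end{proof}

\begin{remark}
The factor $1/r^3$ in Theorem \ref{thm:ES} cannot be replaced by anything of larger order than $(\log r)/r$. The usual product construction shows this. Split $X$ into blocks of size $2(r-2)$, and take the sets that contain exactly half of each block. In an $r$-sunflower of such sets, all the petals meet a given block in the same number $j$ of elements. This needs $(r-2-j)+rj\le2(r-2)$, so $j=0$ in every block, which is impossible. The family has measure $\exp(-O(n(\log r)/r))$.
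\end{remark}

\begin{remark}
Theorem \ref{thm:ES} has two immediate consequences in number theory.

First, every $X\sub[N]$ with $|X|>32r^3\log(4N^2+4)$ has $r$ pairwise disjoint nonempty subsets with the same sum. Indeed, the subsets of $X$ with the most popular sum have measure at least $1/(N^2+1)$, so they include an $r$-sunflower, and we take its petals. This use of sunflowers goes back to Erd\H{o}s and S\'ark\"ozy \cite{ESa}.

Second, Erd\H{o}s asked for the maximum $f_r(N)$ of $\sum_{a\in Y}1/a$ over sets $Y\sub[N]$ in which no $r$ distinct elements have all their pairwise least common multiples equal. Let $F_r(n)$ be the largest size of a family in $2^{[n]}$ with no $r$-sunflower, and put $\kappa_r=\limsup_n F_r(n)^{1/n}$. Tang and Zhang \cite{TZ} proved that $f_r(N)\le(\log N)^{\kappa_r-1+o(1)}$ for $r\ge3$. Theorem \ref{thm:ES} shows that $\kappa_r<2$, so the trivial bound $O(\log N)$ improves by a power for every $r\ge3$.
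\end{remark}

\section{Proof of Theorem \ref{thm:FR}}\label{sec:FR}

\subsection{A version of Theorem \ref{thm:FR} for words}

Fix $r\ge2$. Let $\alpha_D(k,d)$ be the largest density of a subset of $[D]^k$ that contains no sunflower of width $d$.

\begin{theorem}\label{thm:FRwords}
There are $\gamma\in(0,1]$ and $D_0\ge1$, depending only on $r$, such that for every $d\ge1$ there is $k$ with $d\le k\le2d$ and
\[
\alpha_D(k,d)\le D^{-\gamma d}\qquad\text{for all }D\ge D_0.
\]
\end{theorem}

\begin{proof}[Proof of Theorem \ref{thm:FR} from Theorem \ref{thm:FRwords}]
Take $c=\gamma$ and $C=16\max\{D_0,3^{1/\gamma}\}$. We may assume $n\ge Cd$. Put $\lambda=n/(16d)$ and $D=\lfloor2\lambda\rfloor$, so that $D\ge\lambda\ge D_0$. With $k$ from Theorem \ref{thm:FRwords} we have $Dk\le n/4$. Observation \ref{obs:embed} now gives
\[
\mu(\cF)\le D^{-\gamma d}+2e^{-n/8}\le\lambda^{-\gamma d}+2e^{-2\lambda d}\le3\lambda^{-\gamma d}\le(Cd/n)^{\gamma d}.\qedhere
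\]
\end{proof}

\subsection{Proof of Theorem \ref{thm:FRwords}}

We treat prime powers first, and then combine a bounded number of them.

\begin{prop}\label{prop:pp}
If $q$ is a prime power and $D\ge(2es^3)^2$, then $\alpha_D(2q-1,q)\le D^{-q/(2s)}$.
\end{prop}

\begin{proof}
With $k=2q-1$ and $m=\lceil q/s\rceil$ we have $k/m\le2s$. By Theorem \ref{thm:key}(b) and \eqref{density},
\[
\alpha_D(2q-1,q)\le s\,(2es^2/D)^m\le(2es^3/D)^m\le D^{-m/2}\le D^{-q/(2s)}.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:product}
For all positive integers $k,k',d,d',t$,
\[
\alpha_D(k+k',d+d')^t\le\alpha_D(k,d)+D^{rk}\,\alpha_D(k',d')^t.
\]
\end{lemma}

\begin{proof}
Let $A\sub[D]^k\times[D]^{k'}$ have density $\alpha$ and no sunflower of width $d+d'$. For $x\in[D]^k$ put $N(x)=\{z:(x,z)\in A\}$. Choose $z_1,\ldots,z_t\in[D]^{k'}$ independently and uniformly, and let
\[
A'=\{x\in[D]^k:z_1,\ldots,z_t\in N(x)\}.
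\]
By convexity, the expected density of $A'$ is at least $\alpha^t$.

Let $x^0,\ldots,x^s$ be a sunflower of width $d$ in $[D]^k$. The set $\bigcap_aN(x^a)$ has no sunflower $z^0,\ldots,z^s$ of width $d'$, since otherwise the words $(x^a,z^a)$ would form one of width $d+d'$ in $A$. Its density is thus at most $\alpha_D(k',d')$, and the probability that $x^0,\ldots,x^s$ all lie in $A'$ is at most $\alpha_D(k',d')^t$.

There are at most $D^{rk}$ choices of $x^0,\ldots,x^s$. So, except with probability at most $D^{rk}\alpha_D(k',d')^t$, the set $A'$ has no sunflower of width $d$, and then its density is at most $\alpha_D(k,d)$. Taking expectations proves the lemma.
\end{proof}

\begin{obs}\label{obs:primes}
There is a positive integer $b$ such that every $d\ge1$ is a sum of at most $b$ prime powers, each at least $d/b$.
\end{obs}

\begin{proof}[Justification]
By the three primes theorem with almost equal summands \cite{BH}, every sufficiently large odd $N$ is a sum of three primes, each equal to $(1/3+o(1))N$ and in particular at least $N/4$. This handles large odd $d$. For large even $d$, first subtract an odd prime in $(d/4,d/2]$, which exists by Bertrand's postulate. We obtain four primes, each at least $d/8$. Each of the finitely many remaining $d$ is a sum of ones.
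\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:FRwords}]
With $b$ as in Observation \ref{obs:primes}, set
\[
t=4rsb+1,\qquad \gamma_j=\frac{1}{2sb\,(2t)^{j-1}}\quad(j\in[b]),
\]
and let $\gamma=\gamma_b$ and $D_0=\max\{(2es^3)^2,\,2^{2/\gamma}\}$. Write $d=q_1+\cdots+q_\ell$, where $\ell\le b$ and each $q_j\ge d/b$ is a prime power. Put
\[
d_j=q_1+\cdots+q_j,\qquad k_j=(2q_1-1)+\cdots+(2q_j-1),
\]
so that $d_j\le k_j\le2d$. We show by induction on $j\le\ell$ that, for $D\ge D_0$,
\begin{equation}\label{induct}
\alpha_D(k_j,d_j)\le D^{-\gamma_jd}.
\end{equation}

Proposition \ref{prop:pp} gives $\alpha_D(2q_j-1,q_j)\le D^{-\gamma_1d}$ for every $j$, which includes the case $j=1$ of \eqref{induct}. Suppose that \eqref{induct} holds for some $j<\ell$. Since $\gamma_1t=2r+\gamma_1$, Lemma \ref{lem:product} yields
\[
\alpha_D(k_{j+1},d_{j+1})^t\le D^{-\gamma_jd}+D^{2rd-\gamma_1td}\le2D^{-\gamma_jd}\le D^{-\gamma_jd/2},
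\]
where the last step uses $D^{\gamma/2}\ge2$. Taking $t$th roots gives \eqref{induct} for $j+1$. The case $j=\ell$ proves the theorem, with $k=k_\ell$.
\end{proof}

\section{Proof of Theorem \ref{thm:shadow}}\label{sec:shadow}

Let $\Sigma$ be the union of the members of $\cF$, and color its elements independently and uniformly with colors from $[k]$. A given member of $\cF$ receives all $k$ colors with probability $k!/k^k\ge e^{-k}$. Fix a coloring for which at least $e^{-k}|\cF|$ members do so. Write each of these members as the word whose $i$th letter is its element of color $i$, and let $A\sub\Sigma^k$ be the set of these words.

Letters in different positions have different colors, so a sunflower of positive width in $A$ would be an $r$-sunflower in $\cF$. Hence $A$ is sunflower-free. By Theorem \ref{thm:key}(a), inequality \eqref{large} fails for $q=k$ and $m=\lceil k/s\rceil$.

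Each element of $A_{-B}$, with $|B|=m$, lists a member of $\partial_h\cF$ whose set of colors is $[k]\setminus B$. That member determines both $B$ and the element of $A_{-B}$. Thus $\sum_B|A_{-B}|\le|\partial_h\cF|$, and
\[
|\cF|\le e^k|A|\le e^ks^{m+1}|\partial_h\cF|\le s^2\,(e\,s^{1/s})^k\,|\partial_h\cF|\le r^2\,4^k\,|\partial_h\cF|,
\]
because $s^{1/s}\le3^{1/3}<4/e$ for every positive integer $s$. \qed

\end{document}
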